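\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}

\title[Length spectrum rigidity]{On Length Spectrum Rigidity for endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an endomorphism of $\PP^N_\C$, $N\ge2$, with algebraically independent coefficients is determined up to conjugacy and complex conjugation by its unmarked length spectrum, that is, by the absolute values of the Jacobians at its periodic points. Moreover, every endomorphism outside two explicit classes is determined by its length spectrum up to finitely many conjugacy classes.
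\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical problem in geometry asks how much of a closed hyperbolic surface can be recovered from the lengths of its closed geodesics. The lengths are unmarked: one is not told which geodesic has which length. They still determine the surface up to finitely many choices, and Wolpert \cite{Wol79} proved that they determine a general surface up to isometry.

In holomorphic dynamics, periodic points take the place of closed geodesics. Fix $N\ge1$ and $d\ge2$, write $X=\PP^N$, and let $\End_d$ be the affine variety of endomorphisms of $X$ of algebraic degree $d$. For $f\in\End_d(\C)$, let $P_n(f)$ be the set of fixed points of $f^n$, and put
\[
J_n^f(x)=\det D_xf^n\qquad(x\in P_n(f)).
\]
Let $L_n(f)$ be the multiset of the numbers $|J_n^f(x)|$, each fixed point being counted with its multiplicity. The sequence $(L_n(f))_{n\ge1}$ is the \textbf{length spectrum} of $f$. It is unchanged by conjugacy in $\mathrm{PGL}_{N+1}(\C)$, and by passing to the map $\bar f$ with complex conjugate coefficients.

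\begin{question}\label{question}
Apart from special maps, does the length spectrum determine $f$ up to finitely many conjugacy classes? Does it determine a generic $f$ up to conjugacy and complex conjugation?
\end{question}

Much is known for $N=1$. McMullen \cite{McM87} proved that the multipliers determine a rational map up to finitely many choices, unless it is a flexible Latt\`es map. Ji and Xie proved the same for the length spectrum \cite[Theorem 1.5]{JX23}. They later showed that the multipliers determine a general rational map, and conjectured the corresponding statement for lengths \cite[Conjecture 1.9]{JX25}. Huguin \cite{Hug23} brought the equidistribution of Galois orbits of periodic points into the study of multipliers. For further results see \cite{JXZ23,Zha26} and the survey \cite{Xie25}.

The problem of extending these rigidity theorems to $\PP^N$ is raised, for multipliers, in \cite{JX25}. Gauthier, Taflin and Vigny \cite{GTV23} proved that the complex eigenvalues at periodic points determine a general endomorphism of $\PP^N$ up to finitely many choices. Cantat and Dujardin \cite{CD26} proved a finiteness theorem for H\'enon maps. These results use the complex multipliers, which are algebraic functions of the map. We know of no earlier result on the unmarked length spectrum for $N\ge2$.

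In this article we answer Question \ref{question} in higher dimension. Call $f\in\End_d(\C)$ \textbf{generic} if it lies on no proper subvariety of $\End_d$ defined over $\Q$. Our main theorem is as follows.

\begin{theorem}\label{main}
Let $N\ge2$ and let $f\in\End_d(\C)$ be generic. If $g\in\End_d(\C)$ satisfies $L_n(g)=L_n(f)$ for infinitely many $n$, then $g$ is conjugate to $f$ or to $\bar f$.
\end{theorem}

We deduce it from a statement with explicit hypotheses. Let $\mu_f$ be the equilibrium measure of $f$, and let $\phi_f=\log\|\det Df\|$, computed in the Fubini--Study metric.

\begin{definition}
Let $f,g\in\End_d(\C)$.
\begin{enumerate}
\item $f$ is \textbf{flat} if $\phi_f=c+u\circ f-u$ holds $\mu_f$-almost everywhere, for a constant $c$ and some $u\in L^2(\mu_f)$. It is \textbf{exceptional} if $f^\sigma$ is flat for every field automorphism $\sigma$ of $\C$.
\item $f$ is \textbf{fibred} if, for some $0<r<N$ and some $\Delta$, its irreducible preperiodic subvarieties of dimension $r$ and degree at most $\Delta$ have Zariski dense union.
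\item A \textbf{relation} between $f$ and $g$ is an irreducible subvariety $Z\subsetneq X^2$ which is periodic under $f\times g$ and maps onto both factors. If there is one of dimension $N$, then $f$ and $g$ are \textbf{intertwined}.
\end{enumerate}
\end{definition}

\begin{theorem}\label{finite}
Let $f\in\End_d(\C)$ be neither exceptional nor fibred.
\begin{enumerate}
\item If $L_n(g)=L_n(f)$ for infinitely many $n$, then $f$ is intertwined with $g$ or with $\bar g$.
\item The maps with the same length spectrum as $f$ form finitely many conjugacy classes.
\end{enumerate}
\end{theorem}

For $N=1$ no map is fibred, and by Zdunik's theorem \cite{Zdu90} the flat maps are the power, Chebyshev (up to sign) and Latt\`es maps. So part (2) extends the finiteness theorem of Ji and Xie for non-exceptional maps to every dimension. Some hypothesis is needed for $N\ge2$ as well, since Latt\`es maps give rise to isospectral families there \cite{Hut20}. We do not classify the exceptional or the fibred maps for $N\ge2$. Note also that Theorem \ref{main} excludes a countable union of subvarieties, and we do not show that finitely many suffice.

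Both theorems rest on the next proposition. For $a,b\in\C^*$, write $a\sim b$ if $a/b$ is a root of unity.

\begin{proposition}\label{key}
Let $f,g_1,\dots,g_q\in\End_d(\C)$ with $f$ not exceptional. Let $e_0\ge1$ and $e_1,\dots,e_q$ be integers, and let $\delta>0$. Suppose that for infinitely many $n$ there are a set $T_n\subset P_n(f)$ with $\#T_n\ge\delta d^{nN}$ and injections $y_i:T_n\to P_n(g_i)$ such that
\begin{equation}\label{mult}
J_n^f(x)^{e_0}\sim\prod_{i=1}^qJ_n^{g_i}(y_i(x))^{e_i}\qquad(x\in T_n),
\end{equation}
all these Jacobians being nonzero. Then for some $i$ there is a relation $Z$ between $f$ and $g_i$. If $f$ is not fibred, then $\dim Z=N$, and $J_n^f(x)\sim J_n^{g_i}(y_i(x))$ for this $i$, some $n$ and some $x\in T_n$.
\end{proposition}

The idea is that \eqref{mult} holds under every complex embedding, where it becomes an identity between Birkhoff sums. The sum along the orbit of $x$ is correlated with the position of $x$. Hence the Galois orbits of some of the pairs $(x,g_i^jy_i(x))$ are not equidistributed. This puts many of these pairs on one hypersurface, and a counting argument then produces a periodic subvariety.

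\section{Galois orbits of periodic points and correlation of Jacobians}

In this section we collect the necessary estimates and then prove Proposition \ref{key}. Our references for pluripotential theory and for adelic line bundles are \cite{DS10} and \cite{YZ21}. The degree of a hypersurface in $X^m$ means the total degree of a multihomogeneous equation. The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Equidistribution with a degree bound}

We use two known results.

\begin{theorem}[{\cite[Theorem 2.2]{Yua08}, \cite[Theorem 5.2.2]{YZ21}}]\label{yuan}
Let $\bar P,\bar Q$ be nef adelic $\Q$-line bundles on a projective variety of dimension $D$ over a number field. If $\bar P^{D+1}>(D+1)\bar P^D\bar Q$, then some positive multiple of $\bar P-\bar Q$ has a nonzero section of norm at most $1$ at every place.
\end{theorem}

\begin{theorem}[\cite{Wal77,Sko77}]\label{wald}
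If a nonzero polynomial of degree at most $k$ vanishes to order at least $e$ on a finite set $S\subset\C^D$, then a nonzero polynomial of degree at most $Dk/e$ vanishes on $S$.
\end{theorem}

Theorem \ref{wald} extends to infinite $S$, since a decreasing family of nonzero finite-dimensional vector spaces has nonzero intersection.

Let $K\subset\C$ be a number field, $m\in\{1,2\}$, and $f_1,\dots,f_m\in\End_d(K)$. A \textbf{test family} is a family $\psi=(\psi_\sigma)$ of smooth real functions on $X^m(\C)$, indexed by the embeddings $\sigma:K\to\C$. Put $\|\psi\|=\max_\sigma\|\psi_\sigma\|_{C^2}$ and, for $z\in X^m(\Qb)$,
\begin{align*}
\langle z,\psi\rangle&=\frac1{[K(z):\Q]}\sum_{\tau:K(z)\to\C}\psi_{\tau|K}(\tau z),\\
\mu(\psi)&=\frac1{[K:\Q]}\sum_\sigma\int\psi_\sigma\,d(\mu_{f_1^\sigma}\otimes\cdots\otimes\mu_{f_m^\sigma}).
\end{align*}
A polynomial degree bound in Yuan's equidistribution theorem is due to Yap \cite{Yap24}, with constants depending on the map and on $K$. We need constants which depend only on the height, so we give a separate proof.

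\begin{proposition}\label{equi}
Suppose the coefficient vectors of the $f_i$ have Weil height at most $h$. For every test family $\psi$ and every $\eps>0$, the periodic points $z$ of $f_1\times\cdots\times f_m$ with $|\langle z,\psi\rangle-\mu(\psi)|>\eps$ lie on a complex hypersurface of degree at most $C(1+\|\psi\|/\eps)^3$, where $C=C(N,d,h)$.
\end{proposition}

\begin{proof}
We treat $m=2$ and put $D=2N$; for $m=1$ omit the second factor. We may assume $\mu(\psi)=0$, $\|\psi\|\le1$ and $\eps\le1$. Replacing $\psi_\sigma(z)$ by $\frac12(\psi_\sigma(z)+\psi_{\bar\sigma}(\bar z))$, we may view $\psi$ as indexed by the archimedean places. It suffices to treat the points with $\langle z,\psi\rangle>\eps$.

Choose homogeneous lifts $F_1,F_2$, each having a coefficient equal to $1$. Put $n_v=[K_v:\Q_v]/[K:\Q]$, and use the maximum norm at each place $v$. The usual estimates with the Macaulay resultant give numbers $b_v\ge0$, almost all zero, with $\sum n_vb_v\le C$ and $b_v\ge\log d$ for $v\mid\infty$, such that
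\begin{gather*}
e^{-b_v}\|U\|^d\le\|F_i(U)\|\le e^{b_v}\|U\|^d,\\
\|F_i(U')-F_i(U)\|\le e^{b_v}\|U'-U\|\,\|U\|^{d-1}\quad\text{if }\|U'-U\|\le\|U\|.
\end{gather*}
The Green function $G_{i,v}=\lim d^{-r}\log\|F_i^r\|$ differs from $d^{-r}\log\|F_i^r\|$ by at most $b_vd^{-r}$. One application of $F_i$ multiplies a relative error by at most $e^{2b_v}$. Therefore
\begin{equation}\label{holder}
G_{i,v}(U')\le G_{i,v}(U)+3b_vd^{-r}\quad\text{if }\|U'-U\|\le e^{-2rb_v}\|U\|.
\end{equation}

Let $\bar L$ be $\mathcal O(1,1)$ with the metrics given by $G_{1,v}+G_{2,v}$. It is nef and $\bar L^{D+1}=0$. Let $\bar A$ be $\mathcal O(1,1)$ with the standard model and the Fubini--Study metrics. Let $\mathcal O(\psi)$ be the trivial bundle with $\|1\|=e^{-\psi}$ at the archimedean places. Fix an integer $c_1=c_1(N)$ such that $c_1\bar A+\mathcal O(1+\psi)$ is nef. For rational $0<t\le1$ put
\[
\bar P=\bar L+t(c_1\bar A+\mathcal O(1))+\mathcal O(C_0t^2),\qquad\bar Q=t(c_1\bar A+\mathcal O(1+\psi)),
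\]
where $\mathcal O(1)$ and $\mathcal O(C_0t^2)$ refer to constant functions. Divide all arithmetic intersection numbers by $[K:\Q]$. Since $\bar L^D\mathcal O(\psi)=(L^D)\mu(\psi)=0$, we get
\[
\bar P^{D+1}-(D+1)\bar P^D\bar Q=(D+1)(L^D)C_0t^2+O(t^2)+O(C_0t^3).
\]
The implied constants depend only on $N,d,h$, because the semipositive metrics involved differ from those of fixed multiples of $\bar A$ by at most $Cb_v$. Fix $C_0$ large and let $t$ be small. Theorem \ref{yuan} gives a nonzero form $R$ over $K$, of some bidegree $(k,k)$, with
\[
\log|R(U_1,U_2)|_v\le k\big(G_{1,v}(U_1)+G_{2,v}(U_2)\big)+k(C_0t^2-t\psi_v),
\]
where the last term is present only for $v\mid\infty$.

Let $z$ be periodic, with a lift $(U_1,U_2)$ over $K(z)$, and let $e$ be the order of vanishing of $R$ there. Take a nonzero Taylor coefficient $\beta$ of $R$ at $(U_1,U_2)$, of orders $e',e''$ in the two groups of variables with $e'+e''=e$. Cauchy's inequality on the polydisc in \eqref{holder} gives, at every place above $v$,
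\begin{multline*}
\log|\beta|\le2erb_v-e'\log\|U_1\|-e''\log\|U_2\|\\
+k\big(G_{1,v}(U_1)+G_{2,v}(U_2)+6b_vd^{-r}\big)+k\big(C_0t^2-t\psi_v(z)+Cd^{-r}\big),
\end{multline*}
again with the last term only for $v\mid\infty$. Sum over all places. Weil heights are nonnegative and the canonical height of $z$ is zero, so the product formula gives
\[
t\langle z,\psi\rangle\le C(er/k+d^{-r}+t^2).
\]
Take $t$ comparable to a small fixed multiple of $\eps$, and $r$ minimal with $d^{-r}\le t^2$. Then $\langle z,\psi\rangle>\eps$ forces $e\ge ck\eps^2/r\ge ck\eps^3$. Now apply Theorem \ref{wald} in a product of complex affine charts which contains these countably many points.
\end{proof}

\subsection{Periodic points on hypersurfaces}

In this subsection $f,g\in\End_d(\C)$, and constants depend only on $N,d,\delta$. A probability measure $\nu$ on $P_n(f)$ is \textbf{spread} if it is $f$-invariant and gives each point mass at most $\delta^{-1}d^{-nN}$. The finite set $P_n(f)$ is cut out by forms of degree $d^n+1$. By B\'ezout's theorem, a hypersurface $V\subset X$ contains at most $(d^n+1)^{N-1}\deg V$ of its points. Thus a spread measure satisfies
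\begin{equation}\label{bezout}
\nu(V)\le Cd^{-n}\deg V.
\end{equation}
A \textbf{coupling of level $n$} is a probability measure on $P_n(f)\times P_n(g)$ which is invariant under both $f\times\mathrm{id}$ and $\mathrm{id}\times g$, and whose marginals are spread.

\begin{lemma}\label{nonzero}
Let $Q$ be a nonzero multihomogeneous form on $X^{m+1}$ of total degree at most $\Delta$. If $0=k_0<\dots<k_m$ and $d^{k_a-k_{a-1}}>\Delta$ for all $a\ge1$, then $Q(y,g^{k_1}y,\dots,g^{k_m}y)$ is not identically zero.
\end{lemma}

\begin{proof}
A general fibre of $g^k$ is a reduced complete intersection of $N$ hypersurfaces of degree $d^k$, so no nonzero form of smaller degree vanishes on it. Hence $Q'(y,g^ky)\not\equiv0$ whenever $Q'(y,y')\ne0$ has degree less than $d^k$ in $y$. Substitute the variables of $Q$ one at a time, giving the later ones general values. Before the $a$-th substitution, the degree in $y$ is at most $\Delta d^{k_{a-1}}<d^{k_a}$.
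\end{proof}

\begin{lemma}\label{weight}
If $w$ is a coupling of level $n$ and $H\subset X^2$ is a hypersurface of degree at most $\Delta$, where $\Delta\ge2$, then $n\,w(H)\le C\log\Delta$.
\end{lemma}

\begin{proof}
By invariance, $n\,w(H)$ is the mean cardinality of
\[
I(x,y)=\{j\in\Z/n:(x,g^jy)\in H\}.
\]
Let $R$ be an equation of $H$. By \eqref{bezout}, the points $x$ with $R(x,\cdot)\equiv0$ contribute at most $Cn\Delta d^{-n}$.

Work in an affine chart containing $P_n(f)\cup P_n(g)$. The tuples $(x,y_0,\dots,y_N)$ with $R(x,\cdot)\not\equiv0$ and $R(x,y_a)=0$ for all $a$ form a set of dimension at most $N+(N+1)(N-1)<N(N+1)$. By B\'ezout's inequality \cite{Hei83}, its closure has degree at most $\Delta^{N+1}$, and so does the closure of its projection forgetting $x$. That projection is therefore annihilated by a nonzero form $Q(y_0,\dots,y_N)$ of total degree at most $\Delta'=(N+1)\Delta^{N+1}$.

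Let $\ell$ be minimal with $d^\ell>\Delta'$. Suppose $R(x,\cdot)\not\equiv0$ and $\#I(x,y)>2N\ell$. Then $I(x,y)$ contains $N+1$ elements at mutual cyclic distance at least $\ell$. Putting the largest gap last, write them as $j+k_a$ with $0=k_0<\dots<k_N\le n-n/(N+1)$. By Lemma \ref{nonzero}, $g^jy$ lies on a hypersurface of degree at most $\Delta'd^{n-n/(N+1)}$, which depends only on $Q$ and the $k_a$. There are at most $n^{N+1}$ choices of $j$ and the $k_a$, so \eqref{bezout} gives
\[
n\,w(H)\le2N\ell+Cn^{N+2}\Delta'd^{-n/(N+1)}.
\]
If $\Delta'\le d^{n/(2N+2)}$, the last term is bounded. Otherwise $n\,w(H)\le n\le C\log\Delta$.
\end{proof}

The first step of the next proof is the Noetherian argument familiar from the density form of the dynamical Mordell--Lang problem \cite{BGT15}.

\begin{lemma}\label{periodic}
Let $w_n$ be couplings of level $n$, for infinitely many $n$. Suppose $\inf_nn\,w_n(H)>0$ for some hypersurface $H\subset X^2$. Then there is a relation $Z$ between $f$ and $g$ in which the points of $\bigcup_n\operatorname{supp}w_n$ lying on $Z$ are Zariski dense.
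\end{lemma}

\begin{proof}
Let $\rho(A)$ be the limit of $n\,w_n(A)$ along a nonprincipal ultrafilter. It is finitely additive. Choose a minimal closed subset $Z_0\subset H$ with $\rho(Z_0)>0$. Then $Z_0$ is irreducible, and by \eqref{bezout} it maps onto both factors. Put $r=\dim Z_0$, so that $N\le r<2N$.

For $\Phi=f^a\times g^b$ put $Z_{a,b}=\Phi(Z_0)$. This variety has dimension $r$. Since $\Phi$ preserves each $w_n$, every proper closed subset $V\subsetneq Z_{a,b}$ satisfies
\[
\rho(Z_{a,b}\setminus V)\ge\rho(Z_0\setminus\Phi^{-1}V)=\rho(Z_0).
\]
So the support points are dense in $Z_{a,b}$, and a union of $M$ distinct such varieties has mass at least $M\rho(Z_0)$. The union of those with $0\le a,b<k$ lies on a hypersurface of degree $e^{O(k)}$. By Lemma \ref{weight} it has only $O(k)$ components. Taking $k$ large, we find $(a,b)\ne(a',b')$ with $Z_{a,b}=Z_{a',b'}$.

Let $\ell_1,\ell_2$ be the hyperplane classes of the two factors. The numbers $\ell_1^N\ell_2^{r-N}\cdot Z_0$ and $\ell_1^{r-N}\ell_2^N\cdot Z_0$ are positive. By the projection formula, their ratio is multiplied by $d^{(a-b)(2N-r)}$ when $Z_0$ is replaced by $Z_{a,b}$. Hence $a-b=a'-b'$, and $Z=Z_{a,b}$ is periodic under $f\times g$.
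\end{proof}

\subsection{Variance of the Jacobian}

The asymptotic variance of $\phi_f$ was studied by Zdunik \cite{Zdu90} for $N=1$ and by Dupont \cite{Dup10} in general. The function $\phi_f$ is unbounded, so we cut it into smooth pieces. For integers $s\ge0$ put
\[
\phi_{f,s}=\tfrac12\log(e^{2\phi_f}+e^{-2s}),\qquad a_{f,0}=\phi_{f,0},\qquad a_{f,s}=\phi_{f,s}-\phi_{f,s-1}\quad(s\ge1).
\]
Note that $-1\le a_{f,s}\le0$ for $s\ge1$. For a smooth real function $\chi$ on $X(\C)$, with covariances taken for $\mu_f$, put
\[
\gamma_{s,j}(f)=\begin{cases}\Cov(\chi,a_{f,s}\circ f^j)&j\ge0,\\ \Cov(\chi\circ f^{-j},a_{f,s})&j<0,\end{cases}
\qquad\kappa(f,\chi)=\sum_{s\ge0}\sum_{j\in\Z}\gamma_{s,j}(f).
\]

\begin{lemma}\label{variance}
\begin{enumerate}
\item Uniformly for $f$ in a compact subset of $\End_d(\C)$, we have $\|a_{f,s}\|_{C^2}\le Ce^{4s}$ and $\int|a_{f,s}|\,d\mu_f\le Ce^{-cs}$.
\item The series $\kappa(f,\chi)$ converges normally on compact sets and is continuous in $f$.
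\item $f$ is flat if and only if the asymptotic variance of $\phi_f$ is zero, and if and only if $\kappa(f,\chi)=0$ for every $\chi$.
\end{enumerate}
In particular, the maps which are not flat form an open set.
\end{lemma}

\begin{proof}
(1) The first bound holds because $e^{2\phi_f}$ is smooth, jointly in the point and in $f$. Let $\omega$ be the Fubini--Study form. We have $dd^c\phi_f\ge-C\omega$, and hence $dd^c\phi_{f,s}\ge-C\omega$. By uniform exponential integrability, $\{\phi_f<-s/2\}$ has volume at most $Ce^{-cs}$. Off this set $|a_{f,s}|\le Ce^{-s}$. So $\int|a_{f,s}|\,\omega^N\le Ce^{-cs}$.

Let $T$ be the Green current, so that $\mu_f=T^N$, and put $T_r=d^{-r}(f^r)^*\omega$. Then $T_r\le C^r\omega$, and $T-T_r=dd^cv_r$ with $|v_r|\le Cd^{-r}$. The form $dd^ca_{f,s}$ is a difference of positive closed forms of bounded mass. Integration by parts gives $|\int a_{f,s}(T^N-T_r^N)|\le Cd^{-r}$. Since $a_{f,s}$ has constant sign for $s\ge1$,
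\[
\int|a_{f,s}|\,d\mu_f\le C^{r+1}e^{-cs}+Cd^{-r}.
\]
Take $r$ to be the integer part of a small multiple of $s$.

(2) The operator $\Lambda=d^{-N}f_*$ is the adjoint of composition with $f$ in $L^2(\mu_f)$. It divides the mass of a positive closed $(1,1)$-current by $d$. So if $dd^c\psi\ge-M\omega$, then $\Lambda^j\psi$ is a constant plus $Md^{-j}(u_1-u_2)$, with $u_1,u_2$ being $\omega$-plurisubharmonic with maximum $0$. Such functions are bounded in $L^2(\mu_f)$ \cite{DS10}. Thus
\begin{equation}\label{mixing}
\Big\|\Lambda^j\psi-\int\psi\,d\mu_f\Big\|_{L^p(\mu_f)}\le CMd^{-j}\qquad(p=1,2).
\end{equation}
For $p=1$ the constant is locally uniform in $f$, by the Chern--Levine--Nirenberg inequality. With (1) this gives $|\gamma_{s,j}(f)|\le C\min(e^{-cs},e^{4s}d^{-|j|})$, which is summable. Each term is continuous in $f$, because $\mu_f$ is.

(3) For quasi-plurisubharmonic $\psi,\psi'$, let $B(\psi,\psi')$ be the limit of $1/n$ times the covariance of their Birkhoff sums of length $n$. By \eqref{mixing} it equals the two-sided sum of correlations, and it is continuous in $L^2(\mu_f)$ on each set $\{dd^c\psi\ge-M\omega\}$. Hence $\kappa(f,\chi)=B(\chi,\phi_f)$, and $\kappa(f,\phi_{f,s})\to B(\phi_f,\phi_f)$. Together with the Cauchy--Schwarz inequality, this proves the equivalence of the last two conditions.

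Flatness clearly gives $B(\phi_f,\phi_f)=0$. Conversely, put $\phi^0=\phi_f-\int\phi_f\,d\mu_f$ and $u=\sum_{j\ge1}\Lambda^j\phi^0$, following Gordin \cite{Gor69}. The function $\phi^0+u-u\circ f$ is killed by $\Lambda$, so its squared $L^2$ norm is $B(\phi_f,\phi_f)$. If this is zero, $f$ is flat.
\end{proof}

\subsection{Multiplicative relations between Jacobians}

\begin{proof}[Proof of Proposition \ref{key}]
The statement is invariant under automorphisms of $\C$, so we may assume $f$ is not flat. By Lemma \ref{variance} there are a smooth $\chi$, a number $\kappa_0>0$, and a compact neighbourhood $\Omega$ of $t_*=(f,g_1,\dots,g_q)$ in $\End_d^{q+1}(\C)$, such that $\kappa(\cdot,\chi)\ge\kappa_0$ on the first projection of $\Omega$.

Let $w_n$ be the law of $(f^{j_0}x,g_1^{j_1}y_1(x),\dots,g_q^{j_q}y_q(x))$, where $x\in T_n$ and $j_0,\dots,j_q\in\Z/n$ are uniform and independent. Every tuple in its support satisfies \eqref{mult}. Its projection $w_n^i$ to $P_n(f)\times P_n(g_i)$ is a coupling.

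\smallskip
\emph{Step 1: specialization.} Let $W$ be the smallest subvariety of $\End_d^{q+1}$ over $\Qb$ containing $t_*$. It is defined over a number field $k_0\subset\C$ containing $\sqrt{-1}$. We claim that there are $h,\alpha>0$ and a Zariski dense set of points $t\in W(\Qb)$ of height at most $h$, such that $\sigma(t)\in\Omega$ for a proportion at least $\alpha$ of the embeddings $\sigma$ of $K=k_0(t)$.

Take a finite surjection $\pi:W\to\mathbb A^r$ over $k_0$, of degree $e$. It is \'etale at $t_*$. So $\pi(\Omega\cap W(\C))$ contains a torus $a+\lambda(S^1)^r$ with $a\in\Q(\sqrt{-1})^r$ and $\lambda\in\Q_{>0}$. If $\zeta$ is a tuple of roots of unity, every conjugate of $a+\lambda\zeta$ over $k_0$ lies on this torus. It has at most $e$ preimages, at least one of them in $\Omega$. Hence some Galois orbit over $k_0$ lying above $a+\lambda\zeta$ has a proportion at least $1/e$ of its points in $\Omega$. These orbits have bounded height and are Zariski dense, which proves the claim.

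Fix a finite set $\mathcal N$ of our levels $n$. For $t$ outside a proper subvariety, evaluation at $t$ extends to a specialization to $\Qb$ of all the periodic points of these levels. We can moreover keep any given finite set of nonzero elements of $\overline{k_0(t_*)}$ nonzero. Choose $t$ as in the claim, so that distinct points stay distinct and nonzero Jacobians stay nonzero.

In Steps 2--4, the symbols $f,g_i,w_n$ denote the specialized objects over $K$, and $n\in\mathcal N$. \emph{All constants, and all $o(1)$ terms as $n\to\infty$, are independent of $t$ and $\mathcal N$.}

\smallskip
\emph{Step 2: an identity between correlations.} Define test families by
\[
\chi^0_\sigma=\chi-\int\chi\,d\mu_{f^\sigma},\qquad a_{s,\sigma}=a_{f^\sigma,s},\qquad b^i_{s,\sigma}=a_{g_i^\sigma,s}
\]
if $\sigma(t)\in\Omega$, and by zero otherwise. Let $\E$ denote the average over $(x,y_1,\dots,y_q)$ with law $w_n$ and over all complex embeddings of $K(x,y_1,\dots,y_q)$. Proposition \ref{equi} with $m=1$ and $\eps=\|\psi\|d^{-n/4}$, together with \eqref{bezout}, gives
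\begin{equation}\label{single}
|\E\psi(x)-\mu(\psi)|\le C\|\psi\|d^{-n/4},
\end{equation}
and similarly for each $y_i$. Put $S=\lfloor\sqrt n\rfloor$. By Lemma \ref{variance}(1),
\begin{equation}\label{tail}
\E|a_s(x)|+\E|b_s^i(y_i)|\le Ce^{-cs}\qquad(0\le s\le S).
\end{equation}

Under each embedding, the logarithm of the absolute value of \eqref{mult} is a linear identity between the Birkhoff sums of length $n$ of $\phi_{f^\sigma}$ and of the $\phi_{g_i^\sigma}$. Suppose $\sigma(t)\in\Omega$, and replace each of these functions $\phi$ by $\phi_S$. Where $\phi\ge-S/2$, this changes it by at most $e^{-S}$. Where $\phi<-S/2$, the piece of index $\lfloor S/2\rfloor$ is at most $-1/2$, once $S\ge2$. By \eqref{tail}, the new identity therefore has error at most $Cne^{-S}$ outside an event of probability at most $Cne^{-cS}$. The error is always at most $CnS$. Multiplying by $\chi^0(x)$ and using the invariance of $w_n$, we obtain
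\begin{equation}\label{identity}
e_0\sum_{s\le S}\ \sum_{-n/2<j\le n/2}\Gamma_{s,j}=\sum_{i=1}^qe_i\sum_{s\le S}n\int\theta_s^i\,dw_n^i+o(1),
\end{equation}
where
\[
\Gamma_{s,j}=\E\big[\chi^0(x)a_s(f^jx)\big],\qquad\theta_s^i(x,y)=\langle(x,y),\chi^0\otimes b_s^i\rangle.
\]
Negative powers of $f$ refer to the permutation it induces on $P_n(f)$.

\smallskip
\emph{Step 3: the left side is bounded below.} By \eqref{tail}, $|\Gamma_{s,j}|\le Ce^{-cs}$. For large $|j|$, apply Proposition \ref{equi} to $(f,f)$ and the family $\chi^0\otimes a_s$, whose mean is zero. It gives $|\langle z,\chi^0\otimes a_s\rangle|\le Ce^{4s}d^{-|j|/6}$ for periodic $z$ off a hypersurface of degree at most $d^{|j|/2}$. By Lemma \ref{nonzero} and \eqref{bezout}, the pair $(x,f^jx)$ lies on that hypersurface with probability at most $Cd^{3|j|/2-n}\le Cd^{-|j|/2}$. Hence all terms on the left satisfy
\[
|\Gamma_{s,j}|\le C\min(e^{-cs},e^{4s}d^{-|j|/6}),
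\]
and this bound is summable. For fixed $s$ and $j$, \eqref{single} gives
\[
\Gamma_{s,j}=\frac1{[K:\Q]}\sum_{\sigma(t)\in\Omega}\gamma_{s,j}(f^\sigma)+o(1).
\]
So the left side of \eqref{identity} is at least $\alpha\kappa_0-o(1)$.

\smallskip
\emph{Step 4: the right side comes from one hypersurface.} Proposition \ref{equi} and Lemma \ref{weight} give
\begin{equation}\label{distribution}
n\,w_n^i\{|\theta_s^i|>\eps\}\le C\big(1+s+\log^+(1/\eps)\big).
\end{equation}
Also $|\theta_s^i(x,y)|\le C\langle y,|b_s^i|\rangle\le C$. Apply Proposition \ref{equi} with $m=1$ to $b_s^i$, and use \eqref{bezout} and Lemma \ref{variance}(1). This shows that $|\theta_s^i|\le Ce^{-cs}$ outside a set of mass at most $Ce^{Cs}d^{-n}$. Integrating \eqref{distribution} in $\eps$, we get for $s\le S$ and $0<\eps_0<1$
\begin{align*}
n\int|\theta_s^i|\,dw_n^i&\le C(1+s)e^{-cs},\\
n\int_{|\theta_s^i|\le\eps_0}|\theta_s^i|\,dw_n^i&\le C\eps_0\big(1+s+\log(1/\eps_0)\big).
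\end{align*}
Choose $s_0$ so that the terms with $s>s_0$ contribute at most $\alpha\kappa_0/4$ to \eqref{identity}. Then choose $\eps_0$ so that the sets $\{|\theta_s^i|\le\eps_0\}$ with $s\le s_0$ contribute at most $\alpha\kappa_0/4$. By Proposition \ref{equi}, all the sets $\{|\theta_s^i|>\eps_0\}$ with $s\le s_0$ lie on one hypersurface $H$ of bidegree $(\Delta_0,\Delta_0)$, which does not depend on $n$. Since the $\theta_s^i$ are bounded, Step 3 yields
\begin{equation}\label{mass}
\sum_{i=1}^qn\,w_n^i(H)\ge c_0\qquad(n\in\mathcal N,\ n\ge n_0).
\end{equation}
Here $\Delta_0$, $n_0$ and $c_0>0$ are independent of $t$ and $\mathcal N$.

\smallskip
\emph{Step 5: conclusion.} Return to the original maps. That a finite set lies on no hypersurface of bidegree $(\Delta_0,\Delta_0)$ is expressed by the nonvanishing of a determinant. So in Step 1 we may choose $t$ to preserve this property for every set of pairs of periodic points with levels in $\mathcal N$. Then \eqref{mass} holds for the original couplings, with some complex $H$.

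For each $n$, the hypersurfaces of this bidegree which satisfy \eqref{mass} form a finite union of linear subspaces of a fixed projective space. Since $\mathcal N$ was arbitrary, Noetherianity gives one $H$ which works for all our levels $n\ge n_0$. For some $i$, Lemma \ref{periodic} now gives a relation $Z$ between $f$ and $g_i$ in which the points $(f^ax,g_i^by_i(x))$ are dense.

Suppose $r=\dim Z-N>0$. For $y$ in a dense open set, the fibre $Z_y=\{x:(x,y)\in Z\}$ has pure dimension $r<N$ and bounded degree. If $y$ is periodic, an iterate of $f$ maps $Z_y$ into itself, so its components are preperiodic. Periodic points are Zariski dense, so these fibres have dense union, and $f$ is fibred.

Hence, if $f$ is not fibred, $\dim Z=N$. Choose one of the above points $(x',y')\in Z$, of level $n$, at which both projections are \'etale. If $Z$ has period $p$, then $D_{x'}f^{np}$ and $D_{y'}g_i^{np}$ are conjugate. So $J_n^f(x')^p=J_n^{g_i}(y')^p$. Since Jacobians are constant along cycles, this is the last assertion.
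\end{proof}

\section{Intertwined maps and finiteness of the length isospectral class}

We use three known facts.

\begin{itemize}
\item The map $f^n$ has $1+d^n+\dots+d^{nN}$ fixed points with multiplicity. All but $o(d^{nN})$ of them are repelling, hence simple, and the repelling periodic points are Zariski dense \cite{BD99}.
\item Every point of $\End_d$ is stable for conjugation \cite{Lev11}. So the action of $\mathrm{PGL}_{N+1}$ is proper, conjugacy classes are Zariski closed, and there is a moduli space.
\item If an endomorphism of $\PP^N$ of degree $d$ over the function field $k$ of a complex curve has a Zariski dense set of $k$-rational periodic points, then it is isotrivial \cite[Theorem A]{GV19}.
\end{itemize}

As in \cite{JX23}, we treat $g$ and $\bar g$ as independent variables. Fix $f$, neither exceptional nor fibred. Say that $(g,g')\in\End_d^2(\C)$ is \textbf{matched at level $n$} if the fixed points of $f^n,g^n,g'^n$ can be listed with multiplicity as $(x_l),(y_l),(y'_l)$ in such a way that
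\[
|J_n^f(x_l)|^2=J_n^g(y_l)\,J_n^{g'}(y'_l)\qquad\text{for all }l.
\]
If $L_n(g)=L_n(f)$, then $(g,\bar g)$ is matched at level $n$. The condition is Zariski closed in $(g,g')$. Indeed, the symmetric functions of the $J_n^g(y_l)$ are regular in $g$, and the passage from an ordered list to its symmetric functions is a finite morphism.

\begin{lemma}\label{matched}
If $(g,g')$ is matched at infinitely many levels, then $f$ is intertwined with $g$ or with $g'$.
\end{lemma}

\begin{proof}
At each large such level, at least $\frac12d^{nN}$ indices $l$ have $x_l,y_l,y'_l$ all repelling. We keep only these. Note that $J_n^{\bar f}(\bar x_l)=\overline{J_n^f(x_l)}$.

Suppose that, for infinitely many $n$, at least half of these indices satisfy $J_n^f(x_l)\sim J_n^{\bar f}(\bar x_l)$. For them $J_n^f(x_l)^2\sim J_n^g(y_l)J_n^{g'}(y'_l)$, and Proposition \ref{key} applies to the maps $g,g'$.

Otherwise, let $T_n$ consist of the $x_l$ with $J_n^f(x_l)\not\sim J_n^{\bar f}(\bar x_l)$. Apply Proposition \ref{key} to the maps $g,g',\bar f$ and the identity
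\[
J_n^f(x_l)=J_n^g(y_l)\,J_n^{g'}(y'_l)\,J_n^{\bar f}(\bar x_l)^{-1}.
\]
By the last assertion of that proposition, the map it selects is not $\bar f$.
\end{proof}

\begin{lemma}\label{countable}
The maps in $\End_d(\C)$ which are intertwined with $f$ form countably many conjugacy classes.
\end{lemma}

\begin{proof}
Consider the pairs $(g,Z)$, where $Z$ is an $N$-dimensional relation between $f$ and $g$. Those with a given period and Hilbert polynomial form a constructible set. If the lemma fails, there is thus a family $(g_t,Z_t)$ over a smooth irreducible curve $B$ which is nonconstant in moduli. Let $(g,Z)$ be its generic fibre over $k=\C(B)$, and let $e$ be the degree of the first projection of $Z$.

Choose a dense open set $U\subset X_k$ such that both projections of $Z$ are \'etale at every point $(x,y)$ with $y\in U$. Let $y\in U(\bar k)$ be periodic for $g$. Its fibre in $Z$ is finite and is mapped into itself by an iterate of $f\times g$. So the fibre contains a periodic point $(x,y)$. The point $x$ is periodic for $f$, hence defined over $\C$. It follows that $[k(y):k]\le e$. For suitable $m$, the map $D_yg^m$ is conjugate to $D_xf^m$, so its eigenvalues are constants.

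Fix $t_0\in B$, and keep only those $y$ which specialize above $t_0$ to a repelling point. They are Zariski dense in $X_k$, because the repelling points of $g_{t_0}$ are dense and each of them lifts. For such $y$, the eigenvalues of $D_yg^m$ differ from $1$ at every parameter. So the closure of $y$ in $B\times X$ is a finite \'etale cover of $B$, of degree at most $e$. There are finitely many such covers. Hence all these points are rational over one finite extension of $k$, and $g$ is isotrivial. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Part (1) is Lemma \ref{matched} for $(g,\bar g)$.

For (2), let $V\subset\End_d^2$ be the closed set of pairs matched at every level. By Lemmas \ref{matched} and \ref{countable}, $V(\C)$ is covered by countably many closed sets $O\times\End_d$ and $\End_d\times O$, where $O$ is a conjugacy class. Since $\C$ is uncountable, each irreducible component of $V$ lies in one of them. So there are finitely many classes $O$ such that every $g$ with the length spectrum of $f$ has $g\in O$ or $\bar g\in O$ for one of them.
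\end{proof}

\section{Uniqueness for generic endomorphisms}

In this section $N\ge2$. Generic maps are dense in $\End_d(\C)$, and any two differ by an automorphism of $\C$. So an algebraic property of one of them holds for all. We will compare them with the map $f_0$ given on $\C^N$ by
\[
f_0(z_1,\dots,z_N)=(p_1(z_1),\dots,p_N(z_N)),\qquad p_l(z)=z^d+l.
\]

\begin{lemma}\label{generic}
Let $f$ be generic and let $k\ge1$.
\begin{enumerate}
\item $f$ has no preperiodic subvariety of dimension $0<r<N$.
\item $f$ is not exceptional.
\item There is no nonempty finite set $I$ with $f^{-k}(I)=I$.
\item The only fields between $(f^k)^*\C(X)$ and $\C(X)$ are the $(f^j)^*\C(X)$, $0\le j\le k$.
\item No nontrivial element of $\mathrm{PGL}_{N+1}(\C)$ commutes with $f^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is a theorem of Fakhruddin \cite{Fak14}.

(2) The measure $\mu_{f_0}$ is the product of the $\mu_{p_l}$. On its support, $\phi_{f_0}$ differs from $\sum_l\log|p_l'(z_l)|$ by a continuous coboundary. So its asymptotic variance is the sum of those of the $\log|p_l'|$. These are positive by \cite{Zdu90}, because the critical point $0$ of $p_l$ has an infinite orbit. By Lemma \ref{variance}, generic maps near $f_0$ are not flat.

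(3) Such a set gives a point $x$ with $f^{-m}(x)=\{x\}$ for some $m$. For fixed $m$, the existence of such a point is a closed condition on $f$. It fails for the map induced on $\mathrm{Sym}^N\PP^1=\PP^N$ by a rational function of degree $d$ with no finite backward orbit.

(4) The intermediate fields correspond to the blocks containing a given point, for the monodromy action on a general fibre of $f^k$. Call two points of the fibre siblings if they have the same image under $f$.

The stabilizer of a class of siblings acts on it through the monodromy group of $f$, and this is the full symmetric group. Indeed, over a general line $f$ is a general pencil of a very ample system on a smooth connected curve. Its monodromy is therefore transitive and generated by transpositions.

Next, if $x,x'$ are not siblings, some monodromy element fixes $x'$ and moves $x$ to another sibling. To see this for $f_0$, choose $l$ with $p_l(x_l)\ne p_l(x'_l)$. The local monodromy of $p_l^k$ around $p_l^k(0)$ rotates one class of siblings and fixes all other points. A conjugate of it, acting in the $l$-th coordinate, has the required effect. The same finitely many loops work for all maps near $f_0$, and hence for $f$.

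It follows that in a block with more than one point, each point is accompanied by another sibling, and then by all its siblings. Such a block is the preimage of a block for $f^{k-1}$. Induction on $k$ proves (4).

(5) The conjugation action on $\End_{d^k}$ is proper, so having trivial stabilizer is an open condition. It suffices to treat $f_0^k$. Its critical locus consists of the hyperplane at infinity and of hyperplanes $z_l=\text{const}$, and only the first is totally invariant. So a commuting projective transformation is affine and permutes the coordinate directions. It induces affine conjugacies from each $p_l^k$ to some $p_{l'}^k$. These polynomials are monic and centred, so each conjugacy is $z\mapsto\xi z$ with $\xi^{d^k-1}=1$. Comparing the coefficients of $z^{d^k-d}$ gives $l'=\xi^dl$. Thus $l'=l$ and $\xi^d=1$, so $\xi=1$.
\end{proof}

\begin{lemma}\label{descent}
Let $\varphi$ be a nonconstant endomorphism of $X$ with no preperiodic hypersurface. Let $E$ be a finite extension of $F=\C(X)$, and let $\eta$ be an endomorphism of $E$ extending $\varphi^*$. Then $\eta^m(E)\subset F$ for some $m$.
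\end{lemma}

\begin{proof}
The fields $F\cdot\eta^m(E)$ decrease, so they stabilize at a field $E'$ with $E'=F\cdot\eta(E')$. The normalization of $X$ in $E'$ is then a normalized component of its own pullback by $\varphi$. Hence its branch locus $B$ satisfies $\varphi(B)\subset B$. By purity, $B$ is a hypersurface or is empty, so by hypothesis it is empty. As $X$ is simply connected, $E'=F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generic}(1),(2), Theorem \ref{finite} applies. After replacing $g$ by $\bar g$ if necessary, there is an $N$-dimensional relation $Z$ between $f$ and $g$, of some period $k$. Apply Lemma \ref{descent} to $f^k$ and $E=\C(Z)$, with $\eta$ induced by $(f\times g)^k$. It gives a dominant rational map $A:X\dashrightarrow X$ with $g^{km}(y)=A(x)$ on $Z$. Consequently
\[
A\circ f^k=g^k\circ A.
\]

Write $A$ with coprime forms, and let $I$ be its indeterminacy locus. Both sides of this equation are then written with coprime forms, so $f^{-k}(I)=I$. By Lemma \ref{generic}(1),(3), $I$ is empty, and $A$ is a finite morphism. A preperiodic hypersurface of $g$ would pull back to one of $f$, so $g$ has none.

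Now apply Lemma \ref{descent} to $g^k$ and the extension $A^*\C(X)\subset\C(X)$, with $\eta=(f^k)^*$. We find that $A^*\C(X)$ contains $(f^{km'})^*\C(X)$ for some $m'$. By Lemma \ref{generic}(4), $A=\vartheta\circ f^j$ with $\vartheta$ birational. Comparing indeterminacy loci again shows that $\vartheta$ is a morphism, hence linear. Cancelling $f^j$ gives $\vartheta\circ f^k=g^k\circ\vartheta$.

After conjugating $g$, we therefore have $g^k=f^k$. Then $g^*\C(X)$ contains $(f^k)^*\C(X)$. The same argument and a comparison of degrees give $g=\vartheta'\circ f$ with $\vartheta'$ linear. Since $g$ commutes with $f^k$, so does $\vartheta'$. By Lemma \ref{generic}(5), $\vartheta'$ is the identity, and $g=f$.
\end{proof}

\end{document}
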